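\documentclass[a4paper,10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GT}{\mathrm{G}_2}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\SM}{S^3\times S^3}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\begin{center}
\LARGE\bfseries Half-flat structures on \boldmath{$\SM$}:\\
moduli and global evolution
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify all solutions of Hitchin's flow for left-invariant half-flat
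$\SU(3)$-structures on $\SM$. In each cohomology class the moduli space of
these structures consists of four copies of $\bR^5$, and the flow is governed
by a convex domain in $\bR^3$. A solution is determined by its two endpoints,
and every pair of endpoints that satisfies an explicit ordering condition
occurs. In particular, each closed invariant $3$-form of complex type bounds
exactly one invariant asymptotically conical $\GT$-end and, generically, three
asymptotically locally conical ends for each length of the circle at infinity.
It bounds no other complete invariant end. This determines exactly when a
planarity conjecture of Madsen and Salamon holds.
\end{abstract}

\section{Introduction}

Hitchin \cite{H2} showed that a torsion-free $\GT$-structure, viewed along a
family of equidistant hypersurfaces, is the trajectory of a Hamiltonian flow.
The points of the phase space are half-flat $\SU(3)$-structures
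$(\omega,\gamma)$. For left-invariant structures on $\SM$ the flow is an
ordinary differential equation, and its solutions include the complete metrics
on $S^3\times\bR^4$ of Bryant and Salamon \cite{BS} and of Brandhuber et al
\cite{BGGG}. The first is asymptotically conical (AC). The second is
asymptotically locally conical (ALC): it approaches a circle bundle, with
fibres of constant length, over a cone.

Madsen and Salamon \cite[Theorem 1]{MS}, following work of Schulte-Hengesbach
\cite{SH}, realised the invariant half-flat structures with a given class
$[\gamma]$ as a subset of the variety of commuting pairs of symmetric
$4\times4$ matrices. A solution of the flow then becomes a curve $q(t)$ in
$\bR^3$. On the strength of numerical experiments, they conjectured that a curve
which exists for infinite time must lie in a plane.

The most complete results since then are those of Foscolo, Haskins and
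Nordstr\"om. Assuming an extra $\mathrm U(1)$ symmetry, which confines $q$ to a
plane, they gave criteria for a solution to be ALC or incomplete, constructed AC
ends, and classified the complete simply-connected metrics \cite{FHN1}.
Recently they obtained, by gluing, a family of complete ALC metrics without the
extra symmetry \cite[Theorem 1]{FHN2}, so the conjecture cannot hold without
qualification. These works do not describe the flow off the symmetric planes.

Our purpose is to describe the whole flow, in every cohomology class, with no
extra symmetry and no assumption that there is a singular orbit. After fixing
notation in Section~\ref{sec:inv}, we identify the moduli space in
Section~\ref{sec:moduli}. It has four components, each homeomorphic to $\bR^5$
(Theorem~\ref{thm:moduli}). Up to sign and permutations, the $3$-forms that
occur are the points $q$ of a convex domain $\Omega\subset\bR^3$.

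The main result is Theorem~\ref{thm:main}, stated in Section~\ref{sec:flow}.
We attach to $\Omega$ a boundary at infinity $Y$, made of three rays with a
common endpoint. The centre of this \emph{tripod} stands for AC asymptotics, and
the other points for ALC asymptotics with a given circle. Every maximal solution
starts on $\partial\Omega$ and ends on $\partial\Omega\cup Y$. Conversely,
exactly one solution runs from $\xi\in\overline\Omega$ to
$\eta\in\overline\Omega\cup Y$, provided only that each coordinate of $\eta$
exceeds that of $\xi$. This condition is vacuous when $\eta\in Y$.

The case of finite $\eta$ is settled in Section~\ref{sec:flow}. For invariant
structures on $\SM\times[0,1]$ it answers Donaldson's questions \cite{D} on the
existence, uniqueness and volume of $\GT$-structures with prescribed boundary
$3$-form. In Section~\ref{sec:asym} we prove that a solution either develops a
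curvature singularity or is AC or ALC, and in Section~\ref{sec:end} that its end
can be prescribed in exactly one way. The final section returns to the
conjecture of \cite{MS}. It is true for the solutions through a $3$-form with
$q_1=q_2=q_3$, such as the one used for the space curves plotted there, and
false for every other $3$-form.

Several ingredients are borrowed. The diagonal form of the equations comes from
\cite{MS}. The concavity on which everything rests is an instance of Hitchin's
second variation formula \cite{H1}, and we use it through the logarithm of the
volume Lagrangian of \cite[Section 3]{FHN1}. The monotone pairing of two
solutions is a standard device for convex variational problems; see
Rockafellar \cite{R}. All our uniqueness statements refer to invariant
structures.

\section{Invariant \boldmath{$\SU(3)$}-structures in diagonal form}
\label{sec:inv}

Let $M=\SM$ carry a left-invariant coframe with $de^1=e^{35}$, $de^3=e^{51}$,
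$de^5=e^{13}$, and likewise for $e^2,e^4,e^6$. An $\SU(3)$-structure is a pair
of forms given in some coframe by
\begin{equation}\label{eq:model}
\omega=\alpha^{12}+\alpha^{34}+\alpha^{56},\qquad
\gamma=\alpha^{135}-\alpha^{146}-\alpha^{236}-\alpha^{245}.
\end{equation}
It is \emph{half-flat} if $d\gamma=0=d(\omega^2)$. Hitchin's quartic invariant
takes the value $\lambda=-4(\alpha^{123456})^2$ on this $\gamma$, and a $3$-form
with $\lambda<0$ is said to be of \emph{complex type}. Invariant structures are
\emph{equivalent} if they differ by an inner automorphism of $M$. Such
automorphisms act through $\SO(4)/\pm1$. Throughout, $(i,j,k)$ denotes a
permutation of $(1,2,3)$, $\one=(1,1,1)$, $\bR_+=(0,\infty)$, and $K$ is a
positive constant that may change from line to line.

We recall what we need from \cite[Sections 3 and 5]{MS}. A closed invariant
$3$-form can be written uniquely as
\[
\gamma=ae^{135}-be^{246}+d\beta,\qquad
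\beta=\sum_{m,n=1}^3\beta_{mn}\,e^{2m-1}\wedge e^{2n}.
\]
We denote its cohomology class by $c=(a,b)$; the sign of $b$ is opposite to
that in \cite{MS}. Forms like $\beta$ correspond $\SO(4)$-equivariantly to
trace-free symmetric $4\times4$ matrices. The matrix $Q$ of $\beta$ has diagonal
entries
\begin{equation}\label{eq:Q}
-\beta_{11}-\beta_{22}-\beta_{33},\qquad
\beta_{jj}+\beta_{kk}-\beta_{ii}\quad(i=1,2,3),
\end{equation}
and is diagonal exactly when $(\beta_{mn})$ is. By \cite[Theorem 1]{MS}, the
$2$-form of an invariant half-flat structure is of the same kind as $\beta$, and
its matrix $P$ commutes with $Q$. The structure is therefore equivalent to one
with
\begin{equation}\label{eq:diag}
\omega=\sum p_i\,e^{2i-1}\wedge e^{2i},\qquad
\gamma=ae^{135}-be^{246}+\sum q_i\,d(e^{2i-1}\wedge e^{2i}).
\end{equation}
The remaining freedom is the group $S_4$ that permutes the eigenvalues. It acts
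on $q$ and $p$ simultaneously, by permutations and even changes of sign.

Put
\[
A_i=q_jq_k+aq_i,\qquad B_i=q_jq_k+bq_i,\qquad C_i=q_i^2-q_j^2-q_k^2+ab.
\]
Then $\lambda(\gamma)=-F(q)(e^{123456})^2$, where for each $i$
\begin{align*}
F=4A_iB_i-C_i^2
&=2(q_1^2q_2^2+q_2^2q_3^2+q_3^2q_1^2)-q_1^4-q_2^4-q_3^4\\
&\qquad+4(a+b)q_1q_2q_3+2ab|q|^2-a^2b^2.
\end{align*}
The pair \eqref{eq:diag} is a half-flat $\SU(3)$-structure if and only if
$F=4(p_1p_2p_3)^2>0$ and
\begin{equation}\label{eq:g}
g=\sum_{i=1}^3\frac{A_i(e^{2i-1})^2+C_i\,e^{2i-1}e^{2i}+B_i(e^{2i})^2}{p_jp_k}
\end{equation}
is positive definite. In that case $g$ is its metric.

We write $F_i=\partial F/\partial q_i$ and
\begin{align*}
U_i&=A_i+B_i-C_i=(q_j+q_k)^2-(q_i-a)(q_i-b),\\
V_i&=A_i+B_i+C_i=(q_i+a)(q_i+b)-(q_j-q_k)^2.
\end{align*}
The following identities are checked by expansion:
\begin{gather}
F=U_iV_i-(a-b)^2q_i^2,\label{eq:UV}\\
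F_j+F_k=4(q_j+q_k)V_i,\qquad F_k-F_j=4(q_j-q_k)U_i,\label{eq:dF}\\
A_j+A_k=(q_j+q_k)(q_i+a),\qquad B_j+B_k=(q_j+q_k)(q_i+b),\label{eq:AA}\\
4A_1A_2A_3=a^2F+(2q_1q_2q_3+a|q|^2-a^2b)^2.\label{eq:AAA}
\end{gather}

\section{Parametrising the moduli space}
\label{sec:moduli}

Consider the open set
\[
\Omega=\Omega_c=\{q\in\bR^3\colon\ F>0,\ A_i>0,\ q_j+q_k>0\ \text{ for }i=1,2,3\}.
\]

\begin{lemma}\label{lem:Omega}
Each point of $\{F>0\}$ is carried by a unique even change of sign into the set
$\{F>0,\ A_1,A_2,A_3>0\}$, and this set is the disjoint union of $\Omega_c$ and
$-\Omega_{-c}$. The functions $B_i$, $U_i$, $V_i$, $q_i+a$, $q_i+b$ are positive
on $\Omega$, and $F=0$ on $\partial\Omega$. Translation by $r\one$, $r>0$,
maps $\Omega$ into itself and increases $F$.
\end{lemma}

\begin{proof}
Where $F>0$ we have $A_iB_i>0$, and so $A_1A_2A_3>0$ by \eqref{eq:AAA}. An even
change of sign acts on $(A_1,A_2,A_3)$ as it does on $q$, which gives the first
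claim.

Suppose that $F$ and all the $A_i$ are positive. By \eqref{eq:AA}, the numbers
$q_j+q_k$, $q_i+a$, $q_i+b$ are non-zero and have the same sign. This sign does
not depend on $i$. Indeed, $q_j+q_k>0>q_i+q_k$ would give both $q_j>q_i$ and
$q_i+a>0>q_j+a$. The two signs correspond to $\Omega_c$ and $-\Omega_{-c}$. The
numbers $U_i,V_i$ are values of a positive definite quadratic form.

It follows that $\Omega$ is open and closed in $\{F>0\}$, so $F$ vanishes on
$\partial\Omega$. By \eqref{eq:dF}, $F_1+F_2+F_3>0$ on $\Omega$. A ray in the
direction $\one$ therefore cannot leave $\Omega$.
\end{proof}

\begin{proposition}\label{prop:concave}
The domain $\Omega$ is convex. On it, $f=\log F$ has negative definite Hessian,
and
\begin{equation}\label{eq:hess}
\Hess f(v,v)\leqslant-\tfrac14\,df(v)^2.
\end{equation}
Hence $F^{1/4}$ is concave. Moreover $F(q+\one)\geqslant3$ for $q\in\Omega$.
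\end{proposition}

\begin{proof}
Let $q\in\Omega$. Any $p\in\bR^3_+$ with $4(p_1p_2p_3)^2=F(q)$ makes
\eqref{eq:diag} an $\SU(3)$-structure. The $3$-forms $\chi$ with
$\chi\wedge\omega=0=\chi\wedge\gamma$ make up the module
$\bR\gamma\oplus[\![\Lambda^{2,1}_0]\!]$, whose two summands are irreducible
and inequivalent. In the coframe \eqref{eq:model}, this module contains the
forms
\[
x_0\alpha^{135}-x_1\alpha^{146}-x_2\alpha^{236}-x_3\alpha^{245}.
\]
Rescaling the coframe shows that they have
$\lambda=-4x_0x_1x_2x_3(\alpha^{123456})^2$. On this $4$-dimensional space, the
differential and the Hessian of $\log(-\lambda)$ at $\gamma$ are therefore
$\chi\mapsto\ip\chi\gamma$ and $\chi\mapsto-|\chi|^2$. Both are
$\SU(3)$-invariant, so by Schur's lemma these formulae hold on the whole module.

Now take $\chi=\sum v_i\,d(e^{2i-1}\wedge e^{2i})$ with $v\neq0$. Then
$\chi\neq0$ and $\chi\wedge\omega=0$. Also $\chi\wedge\gamma=0$, since this is
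an exact invariant $6$-form on a closed manifold. Thus
$\Hess f(v,v)=-|\chi|^2<0$ and $df(v)=\ip\chi\gamma$. As $|\gamma|^2=4$, we
obtain \eqref{eq:hess}.

Let $I$ be a segment with endpoints in $\Omega$. The set of $r\geqslant0$ for
which $I+r\one\subset\Omega$ is open, and it contains all large $r$ because
$F(q+r\one)\sim3r^4$ and $A_i(q+r\one)\sim r^2$. For $r$ in this set, concavity
of $f$ and Lemma~\ref{lem:Omega} bound $F$ below on $I+r\one$ by the smaller of
its values at the endpoints of $I$. So the set is also closed, and
$I\subset\Omega$.

Finally, the concave function $r\mapsto F(q+r\one)^{1/4}$ has asymptotic slope
$3^{1/4}$, so its slope is at least $3^{1/4}$ everywhere.
\end{proof}

Each line parallel to $\one$ meets $\Omega$ in a half-line, since $q_i>-a$ on
$\Omega$. Thus $\Omega$ is the region above the graph of an $S_3$-invariant
convex function on the plane $\one^\perp$. Let
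\[
\cM=\cM_c=\{(q,p)\in\Omega_c\times\bR^3_+\colon\ F(q)=4(p_1p_2p_3)^2\}.
\]

\begin{theorem}\label{thm:moduli}
For every $c\in H^3(M)$, the space of equivalence classes of invariant half-flat
structures with $[\gamma]=c$ has exactly four components, each homeomorphic to
$\bR^5$. They are the images of $\cM_c/S_3$ under $(q,p)\mapsto(q,\pm p)$ and of
$\cM_{-c}/S_3$ under $(q,p)\mapsto(-q,\pm p)$. Every closed invariant $3$-form
of complex type belongs to such a structure.
\end{theorem}

\begin{proof}
As $\SO(4)$ is compact, the space is homeomorphic to the quotient by $S_4$ of
the closed subset of diagonal structures. A unique even change of sign gives all
the $p_i$ the same sign. Then \eqref{eq:g} is positive definite exactly when all
the $A_i$ are positive, and Lemma~\ref{lem:Omega} yields the four pieces. The
same lemma gives the last statement.

Use as coordinates on $\cM$ the height of $q$ above $\partial\Omega$ and the
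projections of $q$ and $(\log p_i)$ to $\one^\perp$. They identify $\cM$
equivariantly with $\bR_+\times\{\zeta\in\bC^3\colon\sum\zeta_i=0\}$. The
elementary symmetric functions identify the quotient of the second factor by
$S_3$ with $\bC^2$.
\end{proof}

\begin{example}
For $c=0$, the points of $\Omega$ are the triples of side lengths of Euclidean
triangles, and $F$ is $16$ times the square of the area.
\end{example}

\section{Evolution equations: from one \boldmath{$3$}-form to another}
\label{sec:flow}

An invariant $\GT$-structure on the product of $M$ with an interval can be
written, using normal geodesics, as $\varphi=\omega(t)\wedge dt+\gamma(t)$. Its
metric is $dt^2+g(t)$. It is torsion-free exactly when $(\omega,\gamma)$ is
half-flat and solves Hitchin's equations. These preserve the form
\eqref{eq:diag}, and read \cite[Section 5]{MS}
\begin{equation}\label{eq:hitchin}
\frac{dq_i}{dt}=p_i,\qquad\frac{d}{dt}(p_jp_k)=\frac{F_i}{4p_1p_2p_3}.
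\end{equation}
They are invariant under $(t,p)\mapsto(-t,-p)$ and under
$(c,q,p)\mapsto(-c,-q,-p)$. By Theorem~\ref{thm:moduli}, it is thus enough to
study them on $\cM_c$, for all $c$. A solution that exists for all large $t$
will be called \emph{immortal}. Such a solution is the same thing as a complete
end.

Let $Y$ be the space obtained from $\{1,2,3\}\times(0,\infty]$ by identifying
the three points $(i,\infty)$ to a single point $o$. Consider a curve $q$ whose
coordinates all tend to infinity. We say that it \emph{tends to $o$} if all the
ratios $q_i/q_j$ tend to $1$. For $\ell<\infty$, it \emph{tends to $(i,\ell)$}
if
\[
\frac{q_j}{q_k}\to1,\qquad\frac{q_i^3}{q_jq_k}\to\frac32\ell^3.
\]
For $\xi,\eta\in\bR^3$ we write $\xi\ll\eta$ if $\xi_i<\eta_i$ for all $i$. By
convention, $\xi\ll\eta$ for all $\eta\in Y$.

\begin{theorem}\label{thm:main}
Fix any class $c\in H^3(M)$.
\begin{enumerate}
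\item A maximal solution of \eqref{eq:hitchin} in $\cM$ is defined on an
interval $(T_-,T_+)$ with $T_-$ finite. As $t\to T_-$, the curve $q$ tends to a
point of $\partial\Omega$.
\item If $T_+<\infty$, then $q$ tends to a point of $\partial\Omega$ as
$t\to T_+$, and the curvature is unbounded. If $T_+=\infty$, then $q$ tends to a
point $\eta\in Y$. The end is AC if $\eta=o$, and ALC otherwise.
\item For any $\xi\in\overline\Omega$ and $\eta\in\overline\Omega\cup Y$ with
$\xi\ll\eta$, there is a solution, defined on an open interval, along which $q$
runs from $\xi$ to $\eta$. It is unique up to translation of $t$.
\end{enumerate}
In particular, the maximal solutions modulo translation are in bijection with
the pairs $\xi\ll\eta$ in $\partial\Omega\times(\partial\Omega\cup Y)$, and the
immortal ones with $\partial\Omega\times Y$.
\end{theorem}

The asymptotic models are given in \eqref{eq:AC} and \eqref{eq:ALC} below. The
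proof will be completed in Section~\ref{sec:end}.

\paragraph{Volume as a parameter.}
Put $y_i=p_jp_k$ and $ds=p_1p_2p_3\,dt$. With a dot for $d/ds$, the equations
\eqref{eq:hitchin} become
\begin{equation}\label{eq:sys}
\dot q_i=\frac1{y_i},\qquad\dot y=\nabla f(q).
\end{equation}
These are the Euler--Lagrange equations of the concave Lagrangian
$f(q)+\sum\log\dot q_i$. We consider them on all of $\Omega\times\bR^3_+$. The
quantity
\[
E=F/(y_1y_2y_3)=F\dot q_1\dot q_2\dot q_3
\]
is conserved. The \emph{rescaling} $(q(\kappa s),\kappa^{-1}y(\kappa s))$ of a
solution, where $\kappa>0$, is again a solution, with $E$ multiplied by
$\kappa^3$. The solutions of \eqref{eq:hitchin} in $\cM$ correspond to those of
\eqref{eq:sys} with $E=4$, which we call \emph{normalised}. Each solution has a
unique normalised rescaling.

For two solutions $(q,y)$ and $(\tilde q,\tilde y)$, set
\[
W=\ip{q-\tilde q}{y-\tilde y},\qquad
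\Delta(y,\tilde y)=\sum\frac{(y_i-\tilde y_i)^2}{y_i\tilde y_i}.
\]
Proposition~\ref{prop:concave} gives
\begin{equation}\label{eq:W}
\dot W=-\Delta(y,\tilde y)+\ip{q-\tilde q}{\nabla f(q)-\nabla f(\tilde q)}
\leqslant-\Delta(y,\tilde y),
\end{equation}
and $\dot W<0$ unless the two solutions coincide.

\begin{lemma}\label{lem:est}
Along a solution of \eqref{eq:sys}, $F^{7/12}$ is a concave function of $s$.
For $s_0\leqslant s\leqslant s_1$ we have
\begin{equation}\label{eq:seven}
\ip{y(s)}{q(s)-q(s_0)}\leqslant7(s-s_0),\qquad
\ip{y(s)}{q(s_1)-q(s)}\leqslant7(s_1-s).
\end{equation}
\end{lemma}

\begin{proof}
Write $f_i=F_i/F$. Since $\ddot q_i=-f_i\dot q_i^2$, \eqref{eq:hess} and the
Cauchy--Schwarz inequality give
\[
\ddot f=\Hess f(\dot q,\dot q)-\sum(f_i\dot q_i)^2
\leqslant-\left(\tfrac14+\tfrac13\right)\dot f^2.
\]
This is the first claim. For $x\in\Omega$, concavity of $F^{1/4}$ gives
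\[
0<F(x)^{1/4}\leqslant F(q)^{1/4}\left(1+\tfrac14\ip{\nabla f(q)}{x-q}\right).
\]
Hence the derivative of $\ip y{q-x}$, which is $3+\ip{\nabla f(q)}{q-x}$, is at
most $7$. Integrate this with $x=q(s_0)$ and with $x=q(s_1)$.
\end{proof}

\begin{lemma}\label{lem:ends}
Let $(q,y)$ be a maximal solution of \eqref{eq:sys}, defined on $(S_-,S_+)$.
Then $S_-$ is finite, and $S_+$ is finite if and only if $q$ is bounded. At a
finite end, $q$ tends to a point of $\partial\Omega$ and $y$ stays bounded. For
a normalised solution, an end is finite in $s$ if and only if it is finite
in $t$.
\end{lemma}

\begin{proof}
The $q_i$ increase and exceed $-a$, so $q$ is bounded towards $S_-$. Towards any
end at which $q$ is bounded, it converges, and
$\sum\dot q_i\geqslant3(E/F)^{1/3}$ is bounded away from zero. So that end is
finite. If the limit lay in $\Omega$, then $\dot y$ would be bounded, and $y$
would converge to a point of $\bR^3_+$ because $y_1y_2y_3=F/E$. The solution
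would then extend.

If $S_+<\infty$, the second inequality in \eqref{eq:seven}, with $s$ fixed,
bounds $q(s_1)$. The sum of the two inequalities is
\begin{equation}\label{eq:ybound}
\ip{y(s)}{q(s_1)-q(s_0)}\leqslant7(s_1-s_0),
\end{equation}
and this bounds $y$ near a finite end.

For the last claim, note that $dt=2F^{-1/2}ds$ and use concavity of $F^{7/12}$.
Near a finite end $S$ it gives $F^{-1/2}\leqslant K|s-S|^{-6/7}$. As
$s\to\infty$ it gives $F^{-1/2}\geqslant s^{-6/7}/K$.
\end{proof}

\paragraph{Two finite endpoints.}
The same estimates give compactness right up to $\partial\Omega$.

\begin{lemma}\label{lem:compact}
Let $(q^n,y^n)$ be solutions on a fixed finite interval $(0,S)$, running from
$\xi^n$ to $\eta^n$. Suppose that $\xi^n\to\xi$ and $\eta^n\to\eta$ in $\bR^3$,
with $\xi\ll\eta$. Then a subsequence converges, locally uniformly on $(0,S)$,
to a solution running from $\xi$ to $\eta$.
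\end{lemma}

\begin{proof}
Rescale so that $S=1$. We omit the index $n$; all bounds are uniform in $n$.
Clearly $q$ and $F$ are bounded. By \eqref{eq:ybound}, so is $y$. Integrating
$3(E/F)^{1/3}\leqslant\sum\dot q_i$ shows that $E$ is bounded above. Next,
\[
\sum\dot y_i=\ip{\nabla f(q)}\one\geqslant f(q+\one)-f(q)\geqslant\log3-f(q).
\]
Integrating this gives a lower bound for $\sup_sf(q(s))$. Concavity then gives
$F^{7/12}\geqslant\min(s,1-s)/K$. On each compact subinterval, $F$ and
$y_1y_2y_3=F/E$ are therefore bounded away from zero, and $(q,y)$ stays in a
fixed compact subset of $\Omega\times\bR^3_+$. So a subsequence converges to a
solution on $(0,1)$.

By \eqref{eq:seven}, the derivative of $\log(q_i-\xi_i)$ is at least $1/(7s)$,
and that of $\log(\eta_i-q_i)$ is at most $-1/(7(1-s))$. Hence
\[
0<q_i(s)-\xi_i\leqslant(\eta_i-\xi_i)s^{1/7},\qquad
0<\eta_i-q_i(s)\leqslant(\eta_i-\xi_i)(1-s)^{1/7}.
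\]
These bounds show that the limit has the right endpoints.
\end{proof}

\begin{proposition}\label{prop:two}
Part 3 of Theorem~\ref{thm:main} holds when $\eta\in\overline\Omega$.
\end{proposition}

\begin{proof}
Two solutions from $\xi$ to $\eta$ can be rescaled and translated so that both
are defined on $(0,1)$. As $y$ and $\tilde y$ are bounded, $W$ tends to zero at
both ends. By \eqref{eq:W} the solutions coincide.

Let $\mathcal O\subset\Omega\times\bR^3_+$ be the set of initial values whose
solution exists on $[0,1]$. It is open, and non-empty by rescaling. Taking
endpoints defines a continuous injection from $\mathcal O$ to the convex open
set $\{(\xi,\eta)\in\Omega^2\colon\xi\ll\eta\}\subset\bR^6$. Its image is open
by invariance of domain, and closed by Lemmas~\ref{lem:compact}
and~\ref{lem:ends}. So it is onto. For general $\xi\ll\eta$ in
$\overline\Omega$, apply Lemma~\ref{lem:compact} to the solutions from
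$\xi+\one/n$ to $\eta+\one/n$.
\end{proof}

The next consequence concerns the questions of \cite[Sections 3 and 4]{D}. It
is not needed later.

\begin{corollary}
Let $\varphi$ be any invariant closed $\GT$-structure on $M\times[0,1]$. There
is an invariant torsion-free $\GT$-structure with the same boundary $3$-forms,
whose volume is at least that of $\varphi$.
\end{corollary}

\begin{proof}
Using normal geodesics, write $\varphi=\omega\wedge dt+\gamma$. Here
$(\omega,\gamma)$ is an $\SU(3)$-structure, not necessarily half-flat, with
$d\gamma=0$ and $\partial_t\gamma=d\omega$. Changing the sign of $\varphi$ if
necessary, we may represent each $\gamma(t)$ by a point $x(t)\in\Omega$. The
eigenvalues of $Q(t)$ can be chosen to be $C^1$, and their derivatives are the
diagonal entries of $\partial_tQ$ in a suitable eigenbasis
\cite[Theorems II.5.4 and II.6.8]{K}. The least eigenvalue $-\sum x_i$ is
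simple. By \eqref{eq:Q}, we may thus assume that $x$ is $C^1$, and that at any
given time, in a suitable coframe, $\gamma$ is diagonal and $p_i=dx_i/dt$ is the
coefficient of $e^{2i-1}\wedge e^{2i}$ in $\omega$.

The form $\gamma$ determines the almost complex structure up to sign. By
\eqref{eq:diag} and \eqref{eq:g}, the three coordinate planes are complex lines
for it, and the forms $e^{2i-1}\wedge e^{2i}$ are all positive or all negative
on them. So the $p_i$ are non-zero and of one sign. Reversing $t$ if need be,
$x$ runs from $\xi$ to $\eta$ with $\xi\ll\eta$. Hadamard's inequality for the
Hermitian form $\omega$ gives $\frac12\sqrt F\leqslant p_1p_2p_3$.

Now parametrise $x$ by $[0,1]$ so that $F(x)\dot x_1\dot x_2\dot x_3$ is a
constant $E_0$. In units of $|\int_Me^{123456}|$, the volume of $\varphi$ is
\[
\int\tfrac12\sqrt F\,dt\leqslant\int\left(\tfrac14Fp_1p_2p_3\right)^{1/3}dt
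=(E_0/4)^{1/3}.
\]
The solution $(q,y)$ from $\xi$ to $\eta$ on $[0,1]$ defines a torsion-free
structure of volume $(E/4)^{1/3}$. By concavity,
\[
\log\frac{E_0}E=\int_0^1\Big(f(x)-f(q)+\sum\log(y_i\dot x_i)\Big)ds
\leqslant\int_0^1\big(\ip{\dot y}{x-q}+\ip y{\dot x-\dot q}\big)ds=0.
\]
A time-dependent right translation makes the boundary forms, which are
equivalent, equal.
\end{proof}

\section{Asymptotic behaviour}
\label{sec:asym}

\paragraph{Singularities in finite time.}
These are all of one kind.

\begin{proposition}\label{prop:sing}
If $T_+<\infty$, some left-invariant vector field on $M$ has length asymptotic
to a positive multiple of $(T_+-t)^{-1/3}$. The curvature of $dt^2+g(t)$ is
unbounded as $t\to T_+$.
\end{proposition}

\begin{proof}
Let $\eta\in\partial\Omega$ be the limit of $q$. Since $q$ increases, all the
numbers $\eta_i+a$, $\eta_i+b$, $\eta_j+\eta_k$ are positive. If $\eta_i$ is the
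largest coordinate, then $|\eta_j-\eta_k|$ is less than both $\eta_i+a$ and
$\eta_i+b$. So $V_i(\eta)>0$, and $\nabla F(\eta)\neq0$ by \eqref{eq:dF}.

The function $\ip{\nabla F(\eta)}{q-\eta}$ of $q$ is non-negative on the convex
open set $\Omega$, hence positive. Along the solution $q\ll\eta$, so we may
assume that $F_1(\eta)<0$. By \eqref{eq:dF}, $F_2$ and $F_3$ are then positive
at $\eta$, and so is $V_1$. The bounded functions $y_2,y_3$ are thus eventually
increasing and have positive limits, while $y_1=F/(4y_2y_3)\to0$. Therefore
\[
\sqrt F\,\frac{dF}{dt}=2(F_1y_2y_3+F_2y_1y_3+F_3y_1y_2)
\]
has a negative limit, and $y_1$ is asymptotic to a multiple of $(T_+-t)^{2/3}$.
By \eqref{eq:g}, $V_1/y_1$ is the squared length of a left-invariant vector
field.

The right-invariant field with the same value at $1\in M$ is Killing. It is
therefore a Jacobi field along the geodesic $t\mapsto(1,t)$. If the curvature
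were bounded, it could not blow up in finite time.
\end{proof}

\paragraph{Differences of coordinates.}
By \eqref{eq:dF},
\begin{equation}\label{eq:coop}
\frac d{ds}(q_j-q_k)=\frac{y_k-y_j}{y_jy_k},\qquad
\frac d{ds}(y_k-y_j)=\frac{4U_i}F\,(q_j-q_k).
\end{equation}
This is a linear system with positive coefficients. So either
$q_j\equiv q_k$, or $(q_j-q_k)(y_k-y_j)$ is strictly increasing and $q_j-q_k$
has at most one zero. If both differences are non-negative at some time, they
remain so.

From now on we write
\[
\sigma=q_1+q_2,\quad\rho=q_1-q_2,\quad z=q_3,\quad U=U_3,\quad V=V_3,\quad
\mu=\tfrac14(a-b)^2.
\]
Then $F\leqslant UV$ by \eqref{eq:UV}, $U\leqslant\sigma^2+\mu$, and
\begin{equation}\label{eq:Fs}
F=\sigma^2\big((z+a)(z+b)-\rho^2\big)+\rho^2(z-a)(z-b)-(z^2-ab)^2.
\end{equation}
From $\ddot q_i=-f_i\dot q_i^2$ and \eqref{eq:dF} we obtain
\[
F\ddot\sigma=-\sigma V(\dot\sigma^2+\dot\rho^2)+2\rho U\dot\sigma\dot\rho,\qquad
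F\ddot\rho=\rho U(\dot\sigma^2+\dot\rho^2)-2\sigma V\dot\sigma\dot\rho.
\]
Take $\sigma$ as the independent variable, and denote $d/d\sigma$ by a prime.
Then $|\rho'|<1$, $z'>0$, and
\begin{align}
F\rho''&=(1-\rho'^2)(U\rho-\sigma V\rho'),\label{eq:rho}\\
Fz''/z'&=\sigma V(1+\rho'^2)-2U\rho\rho'-F_3z',\label{eq:z}\\
F\,(\log(Fz'))'&=\sigma V(3+\rho'^2)-4U\rho\rho'.\label{eq:Fz}
\end{align}

\begin{lemma}\label{lem:rho}
Consider an immortal solution with $\sigma\to\infty$ and
$\limsup z/\sigma\leqslant\frac12$. Either $\rho\equiv0$, or else $\rho\rho'<0$
at all times and $\theta=\sigma\rho'/\rho$ is eventually less than $-\frac32$.
In both cases $\rho=O(\sigma^{-3/2})$ and $\rho'=O(\sigma^{-5/2})$, and the
function
\[
N=Fz'/(\sigma^2+\mu)^{3/2}
\]
is non-decreasing along the whole solution.
\end{lemma}

\begin{proof}
Suppose that $\rho\not\equiv0$. By symmetry we may take $\rho>0$ for large
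$\sigma$. As $z$ is bounded below and $V>0$, the hypotheses give
\[
V\leqslant(\tfrac14+o(1))\sigma^2,\qquad
(\tfrac34-o(1))\sigma^2\leqslant U\leqslant\sigma^2+\mu,\qquad
\rho\leqslant(\tfrac12+o(1))\sigma.
\]
Let $\sigma$ be large and $\theta\leqslant\frac54$. Then $U-\theta V>0$, so
\eqref{eq:rho} and $F\leqslant UV$ give
\begin{equation}\label{eq:theta}
\sigma\theta'\geqslant\theta-\theta^2
+(1-\rho'^2)\left(\frac{\sigma^2}V-\theta\,\frac{\sigma^2}U\right).
\end{equation}
If $0\leqslant\theta\leqslant\frac54$, then
$0\leqslant\rho'\leqslant\frac58+o(1)$, and the right-hand side is at least
$-\frac5{16}+\frac{39}{64}\cdot\frac73-o(1)>1$. So if $\theta\geqslant0$ at some
large $\sigma$, then eventually $\theta\geqslant\frac54$. This gives
$\rho\geqslant\sigma^{5/4}/K$, which is absurd.

Thus $\rho'<0$ for large $\sigma$. Then $\rho''>0$ by \eqref{eq:rho}, and so
$\rho'\to0$. For $-\frac32\leqslant\theta\leqslant0$, the right-hand side of
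\eqref{eq:theta} is now at least $4-\theta^2-o(1)>1$. Since $\theta$ cannot
reach $0$, it is eventually less than $-\frac32$. This bounds $\rho$, and
convexity gives $\frac12\sigma|\rho'(\sigma)|\leqslant\rho(\sigma/2)$.

The function $\rho(y_2-y_1)$ is increasing and has the sign of $\rho\rho'$. So
$\rho\rho'<0$ at all times. Whether or not $\rho\equiv0$, \eqref{eq:Fz} now
gives
\[
(\log(Fz'))'\geqslant3\sigma V/F\geqslant3\sigma/(\sigma^2+\mu).\qedhere
\]
\end{proof}

\paragraph{The two kinds of end.}
We can now reduce to a system in the plane.

\begin{proposition}\label{prop:asym}
An immortal normalised solution tends to a point $\eta\in Y$, and
\begin{equation}\label{eq:power}
q_i=m_is^{\nu_i}\big(1+O(s^{-1/5})\big),\qquad
\dot q_i=\nu_im_is^{\nu_i-1}\big(1+O(s^{-1/5})\big).
\end{equation}
The positive constants $m_i,\nu_i$ depend only on $\eta$. We have
$\nu=(\frac37,\frac37,\frac37)$ if $\eta=o$, and
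$\nu=(\frac12,\frac12,\frac13)$ if $\eta=(3,\ell)$ with $\ell<\infty$. If
$\eta=(3,\ell)$ with $\ell\in(0,\infty]$, then $N\to\ell^3/4$.
\end{proposition}

\begin{proof}
By \eqref{eq:coop} we may label the coordinates so that $q_3$ is eventually the
least. Then $z\leqslant\sigma/2$, and $\sigma\to\infty$ by Lemma~\ref{lem:ends}.
So Lemma~\ref{lem:rho} applies. As $N$ is non-decreasing and
$F\leqslant(\sigma^2+\mu)(z+a)(z+b)$, we have $(z+a)(z+b)z'\geqslant\sigma/K$.
Hence $z\geqslant\sigma^{2/3}/K$ for large $\sigma$.

Introduce the variables
\[
\tau=\log\sigma,\qquad u=z^2/\sigma^2\in(0,\tfrac14],\qquad v=z/(\sigma z')>0.
\]
By \eqref{eq:Fs} and the bounds on $\rho$ and $\rho'$, the quotients of
\[
F,\qquad zF_3,\qquad\sigma^2V(1+\rho'^2)-2\sigma U\rho\rho'
\]
by $\sigma^2z^2$ are respectively $1-u$, $2-4u$ and $1$, up to errors
$O(e^{-2\tau/3})$. Since $dv/d\tau=1-v-v\sigma z''/z'$, equation \eqref{eq:z}
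gives
\begin{equation}\label{eq:uv}
\frac{du}{d\tau}=2u\,\frac{1-v}v,\qquad
\frac{dv}{d\tau}=\frac{3-5u}{1-u}-\frac{2-u}{1-u}\,v+(1+v)\,O(e^{-2\tau/3}).
\end{equation}
The two fractions in the second equation lie in $[\frac73,3]$ and $[2,\frac73]$.
So $v$ is bounded, and bounded away from zero. That equation can then be
written as
\[
\frac d{d\tau}(v-1)+\frac{2-u}{1-u}\,(v-1)=\frac{1-4u}{1-u}+O(e^{-2\tau/3}).
\]
As $u\leqslant\frac14$, it follows that $v-1\geqslant-Ke^{-2\tau/3}$. The
derivative of $\log u$ is thus bounded above by an integrable function, and $u$
has a limit $u_\infty$. Consequently $v\to(3-5u_\infty)/(2-u_\infty)$. If
$u_\infty>0$, the first equation forces this limit to be $1$. Hence $(u,v)$
tends to $(\frac14,1)$ or to $(0,\frac32)$.

Without its error term, \eqref{eq:uv} has a linearisation with eigenvalues
$(-7\pm\sqrt{145})/6$ at the first point, and $-\frac23,-2$ at the second. Let
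$D(\tau)$ be the supremum on $[\tau,\infty)$ of the distance to the limit,
measured by the maximum norm in eigencoordinates. Apply variation of constants,
integrating stable coordinates forwards from $\tau$ and the unstable one, if
present, backwards from infinity. All stable eigenvalues are at most $-\frac23$,
so
\[
D(\tau+1)\leqslant(e^{-2/3}+o(1))D(\tau)+Ke^{-2\tau/3}.
\]
Therefore $D=O(e^{-\tau/2})=O(\sigma^{-1/2})$.

Write $\approx$ for equality up to a factor $1+O(\sigma^{-1/2})$. We have
$q_1\approx q_2\approx\sigma/2$ and $q_1'\approx q_2'\approx\frac12$. The two
cases are
\begin{align*}
z&\approx\tfrac12\sigma,&z'&\approx\tfrac12,&F&\approx\tfrac3{16}\sigma^4;\\
z&\approx\kappa\sigma^{2/3},&z'&\approx\tfrac23\kappa\sigma^{-1/3},
&F&\approx\kappa^2\sigma^{10/3}.
\end{align*}
Here $\kappa>0$ arises on integrating $d\log z/d\tau=1/v$. In the first case
$q\to o$ and $N\to\infty$. In the second, $q\to(3,\ell)$ with
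$\ell^3=\frac83\kappa^3$, and $N\to\frac23\kappa^3=\ell^3/4$. Finally, $E=4$
means that $(ds/d\sigma)^3=F(1-\rho'^2)z'/16$. So $s$ is, in the sense of
$\approx$, a multiple of $\sigma^{7/3}$ or of $\sigma^2$, with a coefficient
that depends only on $\eta$. This gives \eqref{eq:power}.
\end{proof}

To return to arc length, integrate $(dt/d\sigma)^3=(1-\rho'^2)z'/(2\sqrt F)$.
Up to factors $1+O(t^{-1})$, we find $q_i=\sqrt3\,t^3/54$ if $\eta=o$, and
$q=(t^3/18,\,t^3/18,\,\ell t^2/6)$ if $\eta=(3,\ell)$ with $\ell<\infty$. To the
same accuracy, the $p_i$ are the derivatives of these expressions. Substitute in
\eqref{eq:g}, noting that $C_1=\sigma\rho-z^2+ab$, $C_2=-\sigma\rho-z^2+ab$, and
that the third numerator is
\[
\tfrac14V(e^5+e^6)^2+\tfrac12(a-b)z\,(e^5+e^6)(e^5-e^6)+\tfrac14U(e^5-e^6)^2.
\]
We see that $dt^2+g(t)$ differs by a tensor of norm $O(t^{-1})$ from,
respectively,
\begin{gather}
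dt^2+\frac{t^2}9\sum_{i=1}^3\big((e^{2i-1})^2-e^{2i-1}e^{2i}+(e^{2i})^2\big),
\label{eq:AC}\\
dt^2+\frac{t^2}6\sum_{n=1}^4(e^n)^2+\frac{t^2}9(e^5-e^6)^2
+\frac{\ell^2}4(e^5+e^6)^2.\label{eq:ALC}
\end{gather}
This is the sense in which we use the terms AC and ALC. The first model is the
cone over the nearly-K\"ahler metric. The second is a circle bundle over the
conifold, with fibres of length proportional to $\ell$. Parts 1 and 2 of
Theorem~\ref{thm:main} are now proved.

\section{Prescribing the end}
\label{sec:end}

\paragraph{Reference solutions.}
We first need one solution for each point of $Y$. These will have the extra
$\mathrm U(1)$ symmetry studied in \cite{FHN1}; the point is to control $\ell$.
Take any $r>0$ so large that the set $\{\rho=0,\ r\leqslant z\leqslant\sigma/2\}$
lies in $\Omega$, and that on it
\[
F\geqslant\tfrac12\sigma^2z^2,\qquad(z^2-ab)^2\leqslant2z^4.
\]
This is possible by \eqref{eq:Fs}. Let $\mathcal P\subset\cM$ be the connected
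set on which $\rho=\rho'=0$, $r\leqslant z\leqslant\sigma/2$ and
$0<z'\leqslant\frac12$.

\begin{lemma}\label{lem:ref}
The solution through any point of $\mathcal P$ is immortal and tends to a point
$(3,\ell)$. The function $\ell\colon\mathcal P\to(0,\infty]$ is continuous and
surjective.
\end{lemma}

\begin{proof}
The forward flow preserves $\mathcal P$, by \eqref{eq:coop}. As $F$ is bounded
away from zero on $\mathcal P$, the solutions are immortal. Their limits have
the stated form because $q_3$ is the least coordinate.

The function $h=Fz'/\sigma^3$ has the same limit $\ell^3/4$ as $N$. By
\eqref{eq:Fs} and \eqref{eq:Fz},
\[
0\leqslant(\log h)'=\frac{3(z^2-ab)^2}{\sigma F}\leqslant\frac{12z^2}{\sigma^3},
\qquad(z^3)'\leqslant6h\sigma.
\]
Let $0<\delta\leqslant\frac1{10}$, and suppose that at some point
\begin{equation}\label{eq:small}
z_0<\delta\sigma_0,\qquad h_0<\delta^3\sigma_0.
\end{equation}
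For as long as $h\leqslant2h_0$ we have $z^3\leqslant7\delta^3\sigma_0\sigma^2$,
and so
\[
\log(h/h_0)\leqslant18\cdot7^{2/3}\delta^2\leqslant66\delta^2<\log2.
\]
Hence $h$ never reaches $2h_0$, and
\begin{equation}\label{eq:trap}
h_0\leqslant\ell^3/4\leqslant e^{66\delta^2}h_0.
\end{equation}

A solution with $\ell<\infty$ eventually satisfies the open condition
\eqref{eq:small}, whatever the value of $\delta$. So \eqref{eq:trap} shows that
$\ell$ is continuous at its initial point. Where $\ell=\infty$, continuity
follows from the inequality $h\leqslant\ell^3/4$, valid at all times. The value
$\infty$ is attained by the solution with $q_1\equiv q_2\equiv q_3$. By
\eqref{eq:trap}, arbitrarily small values are attained with $z=r$, $\sigma=11r$
and $z'$ small. As $\mathcal P$ is connected, $\ell$ is onto.
\end{proof}

\paragraph{Existence.}
We transfer an end from one solution to another by means of the integral
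of $\Delta$.

\begin{lemma}\label{lem:transfer}
Let $(\tilde q^n,\tilde y^n)$ be solutions on $[0,\infty)$ that converge,
uniformly on bounded intervals, to a solution $(\tilde q,\tilde y)$ tending to
$\eta\in Y$. Let $(q^n,y^n)$ be solutions on $(0,n)$ that start at points
$\xi^n\to\xi$, and suppose that $\int_0^n\Delta(y^n,\tilde y^n)\,ds\leqslant L$.
Then a subsequence converges, locally uniformly on $(0,\infty)$, to a solution
$(q,y)$ from $\xi$ to $\eta$ with $\int_0^\infty\Delta(y,\tilde y)\,ds\leqslant L$.
\end{lemma}

\begin{proof}
Note that $\Delta(y,\tilde y)=\sum(y_i/\tilde y_i+\tilde y_i/y_i-2)$. So for
fixed $S$, the integrals of $\dot q^n_i$ and of $1/\dot q^n_i$ over $(0,S)$ are
bounded uniformly in $n$. By the Cauchy--Schwarz inequality,
$q^n_i(S)-\xi^n_i$ lies between two positive constants.
Lemma~\ref{lem:compact} and a diagonal argument give a limit solution on
$(0,\infty)$ that starts at $\xi$. The integral bound follows from Fatou's
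lemma.

Both $q$ and $\tilde q$ are rescalings of immortal normalised solutions. By
\eqref{eq:power}, each ratio $y_i/\tilde y_i$ has a limit in $[0,\infty]$. As
the integral is finite, this limit is $1$. Hence $q_i/\tilde q_i\to1$, and $q$
tends to $\eta$.
\end{proof}

\begin{proposition}\label{prop:exist}
For all $\xi\in\overline\Omega$ and $\eta\in Y$ there is a solution from $\xi$
to $\eta$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ref} and symmetry, some solution $(\tilde q,\tilde y)$ on
$[0,\infty)$ tends to $\eta$. Translating $s$, we may assume that
$\xi\ll\tilde q(0)$. Proposition~\ref{prop:two} provides, after rescaling, a
solution $(q^n,y^n)$ on $(0,n)$ from $\xi$ to $\tilde q(n)$. Its pairing $W$
with $(\tilde q,\tilde y)$ vanishes at $s=n$. For small $s$ we have
$q^n\ll\tilde q$, so $W\leqslant\ip{\tilde q-q^n}{\tilde y}$. Thus \eqref{eq:W}
gives
\begin{equation}\label{eq:L}
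\int_0^n\Delta(y^n,\tilde y)\,ds\leqslant L=\ip{\tilde q(0)-\xi}{\tilde y(0)},
\end{equation}
and Lemma~\ref{lem:transfer} applies.
\end{proof}

\paragraph{Uniqueness.}
The next result completes the proof of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:unique}
Two normalised solutions on $(0,\infty)$ that run from $\xi\in\overline\Omega$
to $\eta\in Y$ coincide.
\end{proposition}

\begin{proof}
Suppose not. Their pairing $W$ tends to zero as $s\to0$, so it is negative for
$s>0$. Put $X_i=1-\tilde q_i/q_i$ and $Z_i=1-\tilde y_i/y_i$ for large $s$. By
\eqref{eq:power} these are $O(s^{-1/5})$, and $q_iy_i\leqslant(3+o(1))s$.
Therefore
\begin{equation}\label{eq:Wup}
|W|=\Big|\sum q_iy_iX_iZ_i\Big|
\leqslant(\tfrac32+o(1))\,s\,(|X|^2+|Z|^2)=O(s^{3/5}).
\end{equation}

We claim that, at all points of the segment from $q(s)$ to $\tilde q(s)$,
\begin{equation}\label{eq:claim}
-\Hess f(w,w)\geqslant(1-o(1))\sum w_i^2/q_i(s)^2\qquad\text{as }s\to\infty.
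\end{equation}
If $\eta=o$, divide all coordinates by $q_1(s)$, and $F$ by $q_1(s)^4$. The
segment shrinks to the point $\one$, and the polynomial $F$ converges to
$(q_1+q_2+q_3)\prod_i(q_j+q_k-q_i)$. For this limit, at $\one$,
\[
-\Hess f(w,w)=4|w|^2-\tfrac89(w_1+w_2+w_3)^2\geqslant\tfrac43|w|^2.
\]
If $\eta=(3,\ell)$ with $\ell<\infty$, divide $\sigma,\rho,z$ by
$\sigma(s),z(s),z(s)$, and $F$ by $\sigma(s)^2z(s)^2$. The segment shrinks to
the point $(1,0,1)$, and \eqref{eq:Fs} converges to $\sigma^2(z^2-\rho^2)$. So
up to a factor $1+o(1)$, the left-hand side of \eqref{eq:claim} is
\[
\frac{2(w_1+w_2)^2}{\sigma^2}+\frac{2(w_1-w_2)^2+2w_3^2}{z^2}
\geqslant\frac{4(w_1^2+w_2^2)}{\sigma^2}+\frac{2w_3^2}{z^2}.
\]
This proves the claim.

Now \eqref{eq:W}, \eqref{eq:claim} and \eqref{eq:Wup} give
\[
\frac d{ds}|W|\geqslant(1-o(1))(|X|^2+|Z|^2)\geqslant(\tfrac23-o(1))\frac{|W|}s.
\]
So $|W|\geqslant s^{5/8}/K$ for large $s$, contradicting \eqref{eq:Wup}.
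\end{proof}

\begin{remark}
For $c=0$, the solution from the vertex $\xi=0$ to $o$ is the nearly-K\"ahler
cone, and those from $0$ to the other points of $Y$ are the conically singular
ALC spaces of \cite[Theorem A]{FHN1}. By Theorem~\ref{thm:main}, they are the
only immortal solutions that start at the vertex. No extra symmetry and no rate
of convergence at the vertex need be assumed.
\end{remark}

\section{Planar and non-planar solutions}
\label{sec:planar}

\paragraph{The tripod of complete ends.}
For $\xi\in\Omega$ and $\eta\in Y$, let $\Psi(\xi,\eta)\in\cM$ be the initial
value of the solution from $\xi$ to $\eta$.

\begin{theorem}\label{thm:tripod}
The structures with immortal evolution form a closed subset of the
$5$-manifold $\cM$, and $\Psi$ is a homeomorphism from $\Omega\times Y$ onto
this subset. So for fixed $\gamma$ they form a properly embedded tripod in the
surface $\{p\in\bR^3_+\colon 4(p_1p_2p_3)^2=F\}$.
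\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}, $\Psi$ is a bijection onto the subset in question. We
show that it is continuous and proper.

First take $\xi=r\one$, with $r$ as in Lemma~\ref{lem:ref}. The points of
$\mathcal P$ over $\xi$ are parametrised by $z'\in(0,\frac12]$. On this interval
$\ell$ is continuous and injective, and $\ell(\frac12)=\infty$. For finite
$\ell$, the solution from $\xi$ to $(3,\ell)$ has $\rho\equiv0$ by uniqueness.
It starts with $z'<\frac12$, as otherwise \eqref{eq:coop} would give
$q_3\geqslant q_1$ for all later times. So $\ell\colon(0,\frac12]\to(0,\infty]$
is a continuous bijection, hence a homeomorphism. Thus $\Psi(r\one,\cdot)$ is
continuous on $Y$.

Now let $(\xi^n,\eta^n)\to(\xi,\eta)$ in $\Omega\times Y$, and choose $r$ with
$\xi^n\ll r\one$ for all $n$. Construct the solution from $\xi^n$ to $\eta^n$ as
in Proposition~\ref{prop:exist}, taking as reference the normalised solution
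from $r\one$ to $\eta^n$. These references converge, so the constants
\eqref{eq:L} are bounded. By Lemma~\ref{lem:transfer}, every subsequence has a
further subsequence that converges to a solution from $\xi$ to $\eta$. As
$\xi\in\Omega$, the limit extends through $s=0$, and so the initial values
converge too. Hence $\Psi$ is continuous.

Finally, $N$ is a positive continuous function on $\cM$, and
$N(\Psi(\xi,(3,\ell)))\leqslant\ell^3/4$ by Lemma~\ref{lem:rho} and
Proposition~\ref{prop:asym}. So $\ell$ is bounded away from zero on the preimage
of a compact set, and likewise on the other two rays. Thus $\Psi$ is proper.
\end{proof}

The classification can also be stated without choosing a diagonal form
for $\omega$.

\begin{corollary}
Let $\gamma$ be a closed invariant $3$-form of complex type, represented by
$q\in\Omega_c\cup(-\Omega_{-c})$. Consider the invariant $2$-forms $\omega$ for
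which $(\omega,\gamma)$ is half-flat and has immortal evolution. Exactly one of
them gives an AC end, and all the others give ALC ends. For each
$\ell\in(0,\infty)$, the number of inequivalent ones with parameter $\ell$ is
the number of distinct values among $q_1,q_2,q_3$.
\end{corollary}

\begin{proof}
Changing the signs of both forms, we may assume that $q\in\Omega$. A structure
with negative $p_i$ has finite lifetime, by part 1 of Theorem~\ref{thm:main}.
By Theorems~\ref{thm:moduli} and~\ref{thm:main}, the equivalence classes in
question therefore correspond to the orbits in $Y$ of the stabiliser of $q$ in
$S_3$. For the AC solution, uniqueness gives $p_j=p_k$ whenever $q_j=q_k$. By
\eqref{eq:Q}, the matrix $P$ is then scalar on each eigenspace of $Q$. So this
$\omega$ is fixed by every inner automorphism that fixes $\gamma$.
\end{proof}

\paragraph{The planarity conjecture.}
It remains to decide which immortal solutions lie in a plane.

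\begin{theorem}\label{thm:planar}
Let $\xi\in\overline\Omega$. For $\ell<\infty$, the solution from $\xi$ to
$(i,\ell)$ lies in an affine plane if and only if $\xi_j=\xi_k$. The solution
from $\xi$ to $o$ lies in an affine plane if and only if two coordinates of
$\xi$ agree. In particular, the immortal solutions from $\xi$ are all planar if
and only if $\xi_1=\xi_2=\xi_3$, and none is planar if the $\xi_i$ are distinct.
\end{theorem}

\begin{proof}
If a transposition fixes $\xi$ and $\eta$, then by uniqueness it fixes the
solution. So the conditions are sufficient.

Let $\eta=(3,\ell)$ with $\ell<\infty$, and let $\xi_1\neq\xi_2$. Then $\rho$ is
non-zero and tends to zero, whereas $z\to\infty$ and $z/\sigma\to0$. So
$\rho,1,z,\sigma$ are linearly independent, and the curve is not planar.

Let $\eta=o$, let the $\xi_i$ be distinct, and suppose that the curve is planar.
Lemma~\ref{lem:rho} applies to every labelling of the coordinates. So all the
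differences $q_j-q_k$ are non-zero and tend to zero, and the plane contains the
line $\bR\one$. We can write $q=m\one+\rho w$, where $m$ is the mean of the
$q_i$ and $w$ is a constant vector. Then
\[
\dot q_i=\dot m\big(1+\kappa(q_i-m)\big),\qquad\kappa=\dot\rho/(\rho\dot m).
\]
By \eqref{eq:power} and Lemma~\ref{lem:rho},
$\kappa m=(1+o(1))\theta\leqslant-\frac32+o(1)$. At any fixed time we have
$F_i=4R(q_i)$, where
\[
R(x)=x(|q|^2-2x^2+ab)+(a+b)(x^2-3mx+q_1q_2+q_2q_3+q_3q_1).
\]
Put $G(x)=R(x)(1+\kappa(x-m))^2$, so that $F\ddot q_i=-4\dot m^2G(q_i)$. As
$\ddot q$ lies in the span of $\one$ and $q$, the three points $(q_i,G(q_i))$
are collinear. By Rolle's theorem, $d^2G/dx^2$ vanishes somewhere between the
least and the greatest $q_i$.

On that interval, as $s\to\infty$, both $x/m$ and $1+\kappa(x-m)$ tend to $1$,
because they do so at its endpoints. The polynomial $R$ and its first two
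derivatives are asymptotic there to $m^3$, $-3m^2$ and $-12m$. Hence
\[
\frac1{2m}\frac{d^2G}{dx^2}=(1+o(1))(\kappa m)^2-(6+o(1))\kappa m-6+o(1).
\]
This is positive for large $s$, a contradiction.
\end{proof}

\begin{example}
The space curves plotted in \cite[Section 6]{MS} have $c=0$ and pass through
$q=\one$, with the direction of time reversed. Our results prove what was
observed there. The immortal ones are the nearly-K\"ahler line and the three
planar ALC families, with initial values $p_j=p_k>p_i$. Every other curve ends
in a curvature singularity. If the equilateral triangle $\one$ is replaced by
$q=(3,4,5)$, there is again a full tripod of immortal solutions, but not one of
them is planar.
\end{example}

\end{document}
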